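\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}
\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\cI{\mathscr{I}}
\newcommand\cO{\mathscr{O}}
\newcommand\cR{\mathscr{R}}
\newcommand\Mbar{\overline{\mathscr{M}}}
\newcommand\CH{\operatorname{CH}}
\newcommand\pic{\operatorname{Pic}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\dv{\operatorname{div}}

\begin{document}
\title{Signatures of Kodaira fibrations of fixed fibre genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for each $g\geq 3$ all sufficiently large multiples of $4$ are signatures of Kodaira fibrations with fibres of genus $g$. We also prove that Kodaira fibrations with a section generate the second homology of the pointed mapping class group, up to torsion if $g=3$. Both results follow from an integral moving theorem for one-cycles on open varieties.
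\end{abstract}
\maketitle

\section*{Introduction}
A basic invariant of a surface bundle over a surface is its signature. Kodaira \cite{Kod} and Atiyah \cite{At} showed that it can be nonzero, by constructing what are now called \emph{Kodaira fibrations}: smooth non-isotrivial families of connected projective curves over a smooth connected projective curve. For differentiable bundles the possible values have long been known. Meyer \cite{Me} proved that the signature is divisible by $4$, and that every multiple of $4$ occurs in every fibre genus $g\geq 3$. For $g\geq 4$, a quarter of the signature identifies the second homology of the mapping class group $\Mod_g$ with $\ZZ$ (\cite{Ha}, \cite{KS}).

For Kodaira fibrations the corresponding problem has remained open. Explicit examples are mostly branched covers of products of curves (\cite{BD}, \cite{CR}, \cite{LLR}, \cite{PS}). They have special fibre genera, and the smallest signature obtained in these papers is $16$. Complete intersections in the Satake compactification of $M_g$ give examples for all $g\geq 3$, but do not tell whether holomorphic bundles obey a stronger divisibility than Meyer's. In fact we know of no published example, in any genus, with signature $4$ modulo $8$. We show that there is no further divisibility.

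\begin{maintheorem}[Corollary \ref{cor:signature}]
Let $g\geq 3$. All but finitely many positive multiples of $4$ are signatures of Kodaira fibrations of fibre genus $g$.
\end{maintheorem}

A Kodaira fibration $S$ with a holomorphic section $\Sigma$ has a second invariant, the self-intersection $\Sigma^2$, and it defines a class in the homology of the mapping class group $\Mod_{g,1}$ of a surface with one marked point. The two invariants satisfy no joint congruence either.

\begin{maintheorem}[Theorem \ref{thm:cone}, Corollary \ref{cor:homology}]
Let $g\geq 3$.
\begin{enumerate}
\item There is a nonempty open cone in $\mathbb{R}^2$ in which all but finitely many lattice points are of the form $(\sigma(S)/4,-\Sigma^2)$, for a Kodaira fibration $S$ of fibre genus $g$ with a section $\Sigma$.
\item Kodaira fibrations with a section generate $H_2(\Mod_{g,1},\ZZ)$ and $H_2(\Mod_g,\ZZ)$ if $g\geq 4$. They generate these groups modulo torsion if $g=3$.
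\end{enumerate}
\end{maintheorem}

Part (2) is a form of the integral Hodge conjecture for one-cycles, a conjecture which fails in general \cite{Kol}. In our case the required cycles are easy to write down inside the boundary of the stack of stable curves, and a theorem of Graber and Vakil \cite{GV} shows that \emph{multiples} of them can be moved off the boundary. The difficulty is to get rid of the multiple. We do this in general.

\begin{maintheorem}[Theorem \ref{thm:moving}]
Let $U$ be a dense open subset of a smooth projective variety $P$. Suppose that $U$ has some projective compactification with boundary of codimension at least $2$, and that $H^2(U,\QQ)$ is spanned by divisors. If a positive multiple of $z\in\CH_1(P)$ is represented by a cycle supported in $U$, then $z$ is numerically equivalent to a cycle supported in $U$.
\end{maintheorem}

Our argument gives no bound on the finitely many exceptions. In particular it does not decide whether a Kodaira fibration can have signature at most $12$, a question of Lee, L\"onne and Rollenske \cite{LLR}.

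\subsection*{Structure of the paper}
In Section \ref{sec:curves} we write down two boundary cycles on $\Mbar_{g,1}$, dual to the classes $\lambda$ and $\psi$ (Proposition \ref{prop:cycles}), and we construct a variety $U$ to which the last theorem applies (Lemma \ref{lm:U}).

Section \ref{sec:moving} proves that theorem and does not depend on Section \ref{sec:curves}. We reduce to a threefold (Lemma \ref{lm:threefold}), where the obstruction to moving is a torsion class in a $K$-group of the boundary. We show that this class can be cancelled (Lemma \ref{lm:torsion}), and conclude by linkage (Lemma \ref{lm:link}). The results on Kodaira fibrations are deduced in Section \ref{sec:kodaira}.

\subsection*{Assumptions}
The ground field is $\CC$, varieties are irreducible, and $g\geq 3$. Cycles have integer coefficients unless we say otherwise. For Chow groups of quotient stacks we refer to \cite{EG}.

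\section{Some curves in the stack of stable curves}\label{sec:curves}
\subsection{}\label{ss:facts}
Let $\Mbar_{g,1}$ be the stack of stable one-pointed curves. Write $\overline{M}_{g,1}$ for its coarse space, $\lambda$ for the Hodge class and $\psi$ for the cotangent class. We use three known results.
\begin{itemize}
\item The classes $\lambda$ and $\psi$ form a basis of $H^2(M_{g,1},\QQ)$, and $\lambda$ is a basis of $H^2(M_g,\QQ)$ (\cite{Ha}, \cite{AC}).
\item The normalized Satake compactification $M_g^*$ is projective, and $M_g^*\smallsetminus M_g$ has codimension at least $2$. The morphism $\overline{M}_g\to M_g^*$ sends boundary to boundary, and a positive multiple of $\lambda$ is the pullback of an ample class (see \cite{ACG}).
\item A tautological class in $\CH^i(\Mbar_{g,1})_\QQ$ is supported on the locus of curves with at least $i-g+1$ components of geometric genus $0$ \cite[Theorem $\star$]{GV}.
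\end{itemize}
For $i=3g-3$ the last locus is the union of the closed boundary strata of dimension one. Hence $\lambda^{3g-3}$ and $\lambda^{3g-4}\psi$ are rational combinations of these strata.

\subsection{}
The one-dimensional strata and their intersection numbers are described in \cite[\S 2]{GKM}. We need the relations among them in the Chow group. Call a stable curve \emph{rigid} if it is a zero-dimensional stratum. Any two rigid curves in $\Mbar_{h,k}$ are joined by a chain of maps from $\overline{M}_{0,4}=\PP^1$, because trivalent graphs are connected by elementary moves \cite{HT}.

A stratum of the first kind is swept out by a general pencil of plane cubics, attached at a base point to a rigid curve. Let $e\in\CH_1(\Mbar_{g,1})_\QQ$ be the class of this family. It does not depend on the rigid curve.

A stratum of the second kind is the image of $\overline{M}_{0,4}$, with fixed curves attached to the four legs. Removing the moving vertex from the dual graph divides the legs into connected \emph{blocks}. A block is a rigid curve, or two legs glued together, or a single leg which is the marked point. To a block with $k$ legs and arithmetic genus $h$ (zero in the last two cases) we give the \emph{weight}
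\[\alpha=(h+k-1,\epsilon),\]
where $\epsilon\in\{0,1\}$ is the number of marked points in it. Set $|\alpha|=h+k-1$. A block with $k$ legs can have any weight $\alpha\neq 0$ with $|\alpha|\geq k-1$, and the weights of all the blocks add up to $\omega=(g,1)$.

The class of the map $\overline{M}_{0,4}\to\Mbar_{g,1}$ depends only on the sizes and weights of the blocks. We denote it by
\begin{itemize}
\item $a$, if there is one block;
\item $b_\alpha$, for sizes $1,3$ and weights $\alpha,\omega-\alpha$;
\item $c_\alpha=c_{\omega-\alpha}$, for sizes $2,2$ and weights $\alpha,\omega-\alpha$;
\item $d_{\alpha,\beta}=d_{\beta,\alpha}$, for sizes $1,1,2$ and weights $\alpha,\beta,\omega-\alpha-\beta$.
\end{itemize}

\begin{lemma}\label{lm:span}
The one-dimensional strata lie in the $\QQ$-span of $e$, $a$ and the $b_\alpha$. Moreover $b_\alpha=b_{\omega-\alpha}$ whenever both are defined.
\end{lemma}
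\begin{proof}
Attach blocks to the five legs of $\overline{M}_{0,5}$, and push forward the linear equivalence $D_{12}+D_{34}=D_{13}+D_{24}$ of boundary curves. Along $D_{ij}$ the legs $i$ and $j$ merge into one leg. If they belong to different blocks, then the blocks merge and their weights add up.

The blocks $\{1,2\},\{3,4,5\}$ give $b_\alpha+c_\alpha=2a$ for $1\leq|\alpha|\leq g-2$. As $g\geq 3$, this accounts for every $c_\alpha$. It also proves the last assertion.

The blocks $\{1\},\{2\},\{3,4,5\}$ give $b_{\alpha+\beta}+d_{\alpha,\beta}=b_\alpha+b_\beta$ for $|\alpha|+|\beta|\leq g-2$. Suppose instead that $|\alpha|+|\beta|=g-1$, with $|\alpha|\geq|\beta|$, and set $\gamma=\omega-\alpha-\beta$. The blocks $\{1,2\},\{3,4\},\{5\}$ with weights $\alpha,\gamma,\beta$ give
\[d_{\alpha,\beta}+d_{\gamma,\beta}=2b_\beta.\]
If $|\alpha|\geq 2$, the class $d_{\gamma,\beta}$ has just been treated. Otherwise $|\alpha|=|\beta|=|\gamma|=1$, and permuting the weights we get three equations which determine the three classes $d$.

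Finally, if there are four blocks, one of them has weight $\gamma$ with $|\gamma|\geq 1$. Use the blocks $\{1\},\{2\},\{3,4\},\{5\}$ with the four given weights, placing $\gamma$ on $\{3,4\}$. Then $D_{34}$ is the given stratum, and the other three terms are classes $d$.
\end{proof}

\begin{proposition}\label{prop:cycles}
Set $z_1=e+12a-b_{(1,0)}$ and $z_2=b_{(0,1)}$. The degrees of $(\lambda,\psi)$ on $z_1$ and $z_2$ are $(1,0)$ and $(0,1)$. In $\CH_1(\Mbar_{g,1})_\QQ$ both classes are rational combinations of $\lambda^{3g-3}$ and $\lambda^{3g-4}\psi$.
\end{proposition}
\begin{proof}
Let $\delta_0$ be the divisor of irreducible nodal curves, and $\delta_\alpha=\delta_{\omega-\alpha}$ the divisor of curves with a separating node and sides of weights $\alpha$ and $\omega-\alpha$. Each leg of $\overline{M}_{0,4}$ which is a branch of a node contributes $-1$ to the corresponding divisor, and each of the three degenerate fibres contributes $+1$. So the only nonzero degrees of $\lambda$, $\psi$ and the boundary divisors on our generators are
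\begin{gather*}
\lambda\cdot e=1,\qquad \delta_0\cdot e=12,\qquad \delta_{(1,0)}\cdot e=-1,\qquad \delta_0\cdot a=-1,\\
\psi\cdot b_{(0,1)}=1,\qquad \delta_\alpha\cdot b_\alpha=-1\quad\text{for }\alpha\neq(0,1).
\end{gather*}
This gives the first assertion. With Lemma \ref{lm:span}, it also shows that a combination of one-dimensional strata which has degree zero on all boundary divisors lies in $\QQ z_1+\QQ z_2$.

A general complete intersection curve in $M_g^*$ lies in $M_g$. Hence $\lambda^{3g-3}$ and $\lambda^{3g-4}\psi$ have degree zero on the boundary divisors, and by \ref{ss:facts} they lie in $\QQ z_1+\QQ z_2$. They are independent: the first is a positive multiple of a fibre of $\Mbar_{g,1}\to\Mbar_g$, while $\lambda$ has positive degree on the second.
\end{proof}

\subsection{}
Embed $\overline{M}_{g,1}$ in $\PP^r$ by the cube of a very ample line bundle, so that every curve in it spans at least a $\PP^3$. Let $p\colon\cI\to\Mbar_{g,1}$ be the $\PP^{r-1}$-bundle of pairs $(x,H)$, where $H\in\check\PP^r$ is a hyperplane through $x$. Let $\eta$ be the hyperplane class of $\check\PP^r$. The coarse space of $\cI$ is a normal projective variety $I$, and we write $I^\circ$ for its part over $M_{g,1}$.

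Let $U\subset\cI$ be the open substack where $x$ is a smooth pointed curve without nontrivial automorphisms, and $H$ does not contain the fibre of $M_{g,1}\to M_g$ through $x$. It is a smooth variety, open in $I^\circ$, and it carries a family of smooth pointed curves.

\begin{lemma}\label{lm:U}
The variety $U$ has a projective compactification $X$ with boundary of codimension at least $2$, and $H^2(U,\QQ)$ is spanned by divisors. For $i=1,2$, the class $\eta^{r-1}p^*z_i\in\CH_1(\cI)_\QQ$ is represented by a $\QQ$-cycle supported in $U$.
\end{lemma}
\begin{proof}
A general curve has no nontrivial automorphisms, and a nontrivial automorphism has finitely many fixed points. Together with the choice of the embedding, this shows that $I^\circ\smallsetminus U$ has codimension at least $2$. Therefore $H^2(U,\QQ)$ is spanned by $\lambda$, $\psi$ and $\eta$.

The fibres of $M_{g,1}\to M_g$ are irreducible curves. So the proper surjection $I^\circ\to M_g\times\check\PP^r$ is finite away from the locus where the hyperplane contains the fibre, and this locus has codimension at least $4$. We can thus take for $X$ the normalization of $M_g^*\times\check\PP^r$ in the function field of $I$.

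By Proposition \ref{prop:cycles}, it remains to consider $\eta^{r-1}\lambda^{3g-4}\theta$ for $\theta=\lambda,\psi$. Intersecting general divisors pulled back from $\check\PP^r$ and $M_g^*$, we represent a multiple of $\eta^{r-1}\lambda^{3g-4}$ by a surface in $I^\circ$ with only finitely many points outside $U$. Now write $\theta$ as a rational combination of very ample divisors on $I$ which miss these points.
\end{proof}

\section{Moving one-cycles off the boundary}\label{sec:moving}
\subsection{}
Throughout this section $P$ is a smooth projective variety, $U\subset P$ is a dense open subset, and $D=P\smallsetminus U$. A one-cycle on a variety mapping to $P$ is \emph{interior} if its support maps into $U$. A class in $\CH_1$ is interior if it is represented by an interior cycle. We prove the following.

\begin{theorem}\label{thm:moving}
Suppose that
\begin{enumerate}[\rm(i)]
\item $U$ is an open subset of a projective variety $X$, with complement of codimension at least $2$;
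\item $H^2(U,\QQ)$ is spanned by classes of divisors.
\end{enumerate}
Let $z\in\CH_1(P)$ be such that $Nz$ is interior for some $N>0$. Then $z$ is numerically equivalent to an interior cycle.
\end{theorem}

\subsection{}
We may assume that $n=\dim P\geq 2$. A \emph{relation} is a triple $(S,\nu,\varphi)$, where $S$ is a smooth projective surface, possibly disconnected, $\nu\colon S\to P$ is a morphism, and $\varphi$ is a rational function which is nonzero on each component. Its cycle is $\nu_*\dv\varphi$. We call it \emph{admissible} if the support of $\dv\varphi$ meets $\nu^{-1}(D)$ in finitely many points and is smooth at those points. The cycles of admissible relations form a group $\cR$.

The next lemma refines Chow's moving lemma, by the same method of generic projections \cite[\S 11.4]{Fu}.

\begin{lemma}\label{lm:admissible}
If a one-cycle $\xi$ on $P$ is rationally equivalent to zero and has no component in $D$, then $\xi\in\cR$.
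\end{lemma}
\begin{proof}
Let $\xi$ be the cycle of $(S,\nu,\varphi)$, and let $\Gamma$ be the support of $\dv\varphi$. Discard the components of $S$ which miss $\Gamma$. Fix a finite set $A\subset P$ containing the images of the singular points of $\Gamma$, a point of each component of $D$, and a point of the image of each component of $\Gamma$. We take these last points outside $D$ whenever possible.

Let $\pi\colon P\to\PP^n$ be given by general sections of a high power of an ample line bundle. It is finite and flat, and has the following properties.
\begin{enumerate}[(a)]
\item It is \'etale at the points of $A$.
\item For $a\in A$ we have $\pi^{-1}(\pi(a))\cap D\subset\{a\}$.
\item If a curve $C\not\subset D$ is the image of a component of $\Gamma$, then $\pi$ is \'etale at all points of $\pi^{-1}(\pi(C))\cap D$.
\end{enumerate}
Indeed, a general $\pi$ is \'etale on any given finite set, such as $A$ or $C\cap D$. Identifying two distinct points imposes $n$ conditions on $\pi$, and ramifying at one of them imposes one more. As $\dim D<n$ and $\dim C\times D\leq n$, we get (b) and (c).

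For $\gamma\in\mathrm{PGL}_{n+1}$ consider the scheme
\[S_\gamma=\{(s,x)\in S\times P : \gamma\pi\nu(s)=\pi(x)\},\]
which is finite and flat over $S$. Resolve its components, leaving the smooth locus untouched, and count them with their multiplicities. With the map $x$ and the function $\varphi$ they form a relation whose cycle is $\pi^*\gamma_*\pi_*\xi$ \cite[\S 1.7]{Fu}.

Call $(s,x)$ \emph{critical} if $s\in\Gamma$ and $x\in D$. A component of $S_\gamma$ gives an admissible relation provided that, at each of its critical points, $\nu(s)\notin A$ and $\pi$ is \'etale at $x$. For every curve lying over $\Gamma$ contains a point with $\nu(s)\in A$, so the critical points are finite in number; and at each of them $S_\gamma\to S$ is \'etale and $\Gamma$ is smooth.

Take $\gamma$ general. Then $\gamma\pi(A)$ misses $\pi(D)$. The points of $D$ where $\pi$ ramifies form a set of dimension at most $n-2$, by (a), so $\gamma\pi\nu(\Gamma)$ misses the image of this set. Hence $\pi^*\gamma_*\pi_*\xi\in\cR$.

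Next, join $\gamma_0=1$ to $\gamma_1=\gamma$ by a family $\gamma_t$ over an open subset $J\subset\mathbb{A}^1$. Let $C$ be a component of $\xi$, with normalization $\widetilde C$, and consider
\[\{(c,t,x)\in\widetilde C\times J\times P : \gamma_t\pi(c)=\pi(x)\}.\]
This scheme is finite and flat over $\widetilde C\times J$. After resolving and compactifying it, the function $t/(t-1)$ gives a relation with cycle $\pi^*\pi_*C-\pi^*\gamma_*\pi_*C$. The curve $C$ contains a point of $A\smallsetminus D$, so neither $\pi(C)$ nor $\gamma\pi(C)$ lies in $\pi(D)$. Thus only finitely many points have $t\in\{0,1\}$ and $x\in D$. At these points $\pi$ is \'etale, by (c) and the choice of $\gamma$, so the fibres of $t$ are smooth. The relation is therefore admissible, and we conclude that $\pi^*\pi_*\xi\in\cR$.

It remains to show that $\xi'=\pi^*\pi_*\xi-\xi$ lies in $\cR$. By (a), the graph of $\nu$ occurs in $S_1$ with multiplicity one, and the other components give a relation with cycle $\xi'$. These components meet the graph only where $\pi$ ramifies. By (a) and (b), their critical points satisfy $\nu(s)\notin A$.

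Suppose first that
\begin{equation}\tag{$*$}
\text{no component of $\Gamma$ maps onto a curve in $D$.}
\end{equation}
Then (c) applies to those critical points, so $\xi'\in\cR$. This proves the lemma under the assumption $(*)$. In general, the relation just found for $\xi'$ has finitely many critical points, so it satisfies $(*)$ and $\xi'$ has no component in $D$. By the case already treated, $\xi'\in\cR$.
\end{proof}

\subsection{}
We now transfer the problem to a threefold. The model is Bloch's reduction of Roitman's theorem to surfaces \cite[Lecture 5]{Bl}, but we also have to preserve hypothesis (ii).

\begin{lemma}\label{lm:threefold}
In the situation of Theorem \ref{thm:moving}, there are a smooth projective threefold $Y$, a morphism $h\colon Y\to P$ and a class $z_Y\in\CH_1(Y)$ such that:
\begin{enumerate}
\item the complement $E$ of $Y^\circ=h^{-1}(U)$ is a simple normal crossing divisor, and $Y^\circ\to U$ extends to a morphism $Y\to X$;
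\item $h_*z_Y=z$, and $Nz_Y$ is interior;
\item $H^3(Y,\QQ)\to H^3(E,\QQ)$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
Represent $z$ by a cycle $Z$ with no component in $D$, and $Nz$ by an interior cycle $W$. By Lemma \ref{lm:admissible}, $NZ-W$ is the cycle of an admissible relation $(S,\nu,\varphi)$. Let $\Gamma$ be the support of $\dv\varphi$. The components of $\Gamma$ contracted by $\nu$ are interior. Let $C$ be the disjoint union of the normalizations of the other components, and discard the components of $S$ which miss $C$. Let $R$ be the disjoint union of the normalizations of the curves in $P$ occurring in $\nu(C)$, $Z$ or $W$. We get a finite map $q\colon C\to R$. Set $Q=R\times\PP^1$, with its natural map to $P$.

\emph{Construction.} Choose a finite set $\Lambda\subset C$ of smooth points of $\Gamma$, which meets every component of $C$ and contains all the points over $D$. Choose $u\colon C\to\PP^1$ which is unramified and takes distinct finite values on $q^{-1}(q(\Lambda))$. Then $j=(q,u)\colon C\to Q$ is a closed immersion over a neighbourhood of $j(\Lambda)$. Let $\Lambda'\subset Q$ consist of $j(\Lambda)$, the points of $R\times\{\infty\}$ over $D$, and a general point of each component of $R\times\{\infty\}$. Note that $\Lambda'\cap j(C)=j(\Lambda)$.

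We can find affine open neighbourhoods $S^\circ\supset\Lambda$ and $Q^\circ\supset\Lambda'$ such that $\Gamma\cap S^\circ$ and $j^{-1}(Q^\circ)$ are the same open subset $C^\circ$ of $C$, and $j$ embeds it in $Q^\circ$. Glue $S^\circ$ to $Q^\circ$ along $C^\circ$. The result is an affine surface with normal crossings, mapping to $P$. Embed it in $\mathbb{A}^s$, for some $s\geq 3$, and let $\Theta$ be the closure of its image in $P\times\PP^s$.

Let $Y_0\subset P\times\PP^s$ be the intersection of $n+s-3$ general hypersurfaces of large degree containing $\Theta$. By Bertini's theorem it is a threefold, irreducible and smooth outside $\Theta$. It is also smooth at the images of $\Lambda$ and $\Lambda'$, because there $\Theta$ has embedding dimension at most $3$. Let $Y_1\to Y_0$ be a resolution which is an isomorphism over the smooth locus. We obtain rational maps from $S$ and $Q$ to $Y_1$, over $P$. They are defined at $\Lambda$ and $\Lambda'$, and they induce the same map $C\to Y_1$.

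\emph{Cycles.} Resolve these two rational maps by blowing up over points outside $\Lambda$ and $\Lambda'$. Since $\Gamma\cap\nu^{-1}(D)\subset\Lambda$, the exceptional curves which appear in $\dv\varphi$ are interior. So $\sum_i\operatorname{ord}_{C_i}(\varphi)[C_i]$ is an interior class on $Y_1$, where $C_i$ runs over the components of $C$.

Suppose that $C_i$ has degree $d_i$ over the component $R_i$ of $R$. On $Q$, the divisor $j(C_i)-d_i(R_i\times\{\infty\})$ is linearly equivalent to a combination of fibres over points not mapping to $D$. All these curves meet the preimage of $D$ only in $\Lambda'$. As before, $[C_i]-d_i[R_i\times\{\infty\}]$ is interior on $Y_1$.

Lift $Z$ and $W$ to $Y_1$ through $R\times\{\infty\}$. We have shown that the lift of $NZ-W$ has interior class, and hence so does the lift of $NZ$. Blowing up further over $D$ we obtain $Y$ satisfying (1), and the pullback $z_Y$ of the lift of $Z$ satisfies (2).

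\emph{Cohomology.} For a smooth variety, $H^2(-,\QQ)$ is spanned by divisors if and only if it restricts to zero on some dense open subset. This property is invariant under proper birational morphisms, because classes of degree $2$ extend across closed subsets of codimension $2$. It holds for $V=U\times\PP^s$.

Let $V'$ be the blowup of $V$ along $\Theta\cap V$. The hypersurfaces containing $\Theta$ embed $V'$ in a projective space as a locally closed subvariety. The strict transform $Y'$ of $Y_0\cap V$ is a general linear section of $V'$ of dimension $3$. By the Lefschetz theorem for quasi-projective varieties \cite[Part II, \S 6.10]{GM}, the restriction map in intersection cohomology $IH^2(V',\QQ)\to IH^2(Y',\QQ)$ is an isomorphism.

By the decomposition theorem \cite{BBD}, the intersection cohomology of a variety and the cohomology of a resolution have the same image in the cohomology of any sufficiently small open subset. Hence $IH^2(V',\QQ)$ vanishes on a dense open subset $V_0\subset V\smallsetminus\Theta$. The general section $Y'$ meets $V_0$, and $IH^2(Y',\QQ)$ vanishes on $Y'\cap V_0$. It follows that $H^2(Y^\circ,\QQ)$ is spanned by divisors, so $H^2(Y,\QQ)\to H^2(Y^\circ,\QQ)$ is surjective. Dually $H^4_c(Y^\circ,\QQ)\to H^4(Y,\QQ)$ is injective, which is (3).
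\end{proof}

\subsection{}\label{ss:K}
Fix $Y$, $E$ and $z_Y$ as in Lemma \ref{lm:threefold}, and write $mE\subset Y$ for the subscheme with ideal $I_E^m$. We denote nonconnective algebraic $K$-theory by $K$, and topological $K$-theory by $KU$. We need the following results, for any integer $\ell>0$.
\begin{enumerate}[(K1)]
\item On quasi-projective $\CC$-schemes, $K(-;\ZZ/\ell)$ is insensitive to nilpotents and satisfies Mayer--Vietoris for closed covers (\cite{We}, \cite[\S 9]{TT}).
\item If $V$ is smooth of dimension at most $2$, then $K_i(V;\ZZ/\ell)\to KU^{-i}(V;\ZZ/\ell)$ is bijective for $i\geq 1$ and injective for $i=0$ (\cite{Su}, \cite{PW}).
\item If $I$ and $J$ are ideals of a ring $A$ with $I\cap J=0$, the homotopy fibre of $K(A,I)\to K(A/J,I)$ has no homotopy in degrees at most $1$ (\cite{GL}; in degrees at most $0$ one uses excision \cite{Ba}).
\end{enumerate}

Let $F^\bullet$ be the filtration of $K_0(Y)$ by codimension of support. Classes in $F^2$ have rank zero and trivial determinant, and $c_2$ is additive on $F^2$. Let $T\subset K_0(mE)$ be the group of torsion classes which vanish in $KU^0(E)$.

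Observe that if $\zeta\in F^2$ restricts to a torsion class on $mE$, then this class lies in $T$. Indeed, $c_2(\zeta)$ vanishes in the free group $H^4(E,\ZZ)$, and on a finite complex of real dimension $4$ a class in $KU^0$ is determined by its rank, $c_1$ and $c_2$.

The next lemma is in the spirit of Roitman's theorem for singular surfaces \cite{BPW}: the torsion is governed by topology, whatever $m$ is.

\begin{lemma}\label{lm:torsion}
Every class in $T$ with trivial determinant is the restriction of a torsion class in $F^2K_0(Y)$.
\end{lemma}
\begin{proof}
By (K2), the homotopy fibre of $K(V;\ZZ/\ell)\to KU(V;\ZZ/\ell)$ has no homotopy in degrees $\geq 0$ when $V$ is an intersection of components of $E$. This condition is stable under homotopy pullbacks, so by (K1) it holds for $V=mE$. Therefore $K_1(mE;\QQ/\ZZ)\simeq KU^{-1}(E;\QQ/\ZZ)$. Comparing the two universal coefficient sequences, we find that $T$ is a quotient of
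\[KU^{-1}(E)\otimes\QQ/\ZZ\simeq(\QQ/\ZZ)^{b_1+b_3},\]
where the $b_i$ are the Betti numbers of $E$. In particular $T$ is both divisible and torsion, so the product of two of its elements is zero. We now exhibit two subgroups which fill up $T$.

The group $H^0(mE,\cO^*)$ is divisible, so the Kummer sequence identifies the torsion of $\pic(mE)$ with $H^1(E,\QQ/\ZZ)$. The topologically trivial torsion line bundles form the subgroup $H^1(E,\ZZ)\otimes\QQ/\ZZ$. For such a line bundle $L$, the class $[L]$ is unipotent of finite order, so $[L]-1$ is torsion and lies in $T$. The map $L\mapsto[L]-1$ is a homomorphism, since products vanish in $T$. Its image $T_1$ is isomorphic to $(\QQ/\ZZ)^{b_1}$, and the determinant is injective on $T_1$.

Let $G$ run over the components $E_i$ of $E$ and one smooth very ample divisor of $Y$, and let $\iota\colon G\to Y$ be the inclusion. Consider
\[\bigoplus_G\pic^0(G)_{\rm tors}\longrightarrow F^2K_0(Y),\qquad L\longmapsto\iota_*([L]-1).\]
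This is a homomorphism: $([L]-1)([L']-1)$ is the class of the zero-cycle $c_1(L)c_1(L')$, which vanishes because $L$ is divisible and $L'$ is torsion. Restricting its image to $mE$ we get a divisible subgroup $T_3\subset T$, on which the determinant is trivial.

Taking $c_2$ on each $E_i$ gives a map $T_3\to\prod_i\operatorname{Alb}(E_i)$. The composite is the restriction to torsion points of a homomorphism of abelian varieties $\prod_G\pic^0(G)\to\prod_i\operatorname{Alb}(E_i)$. On rational homology this is, up to sign,
\begin{equation}\label{eq:gysin}
\bigoplus_GH^1(G,\QQ)\xrightarrow{\ \iota_*\ }H^3(Y,\QQ)\longrightarrow\bigoplus_iH^3(E_i,\QQ).
\end{equation}
We claim that \eqref{eq:gysin} has rank $b_3$. The second arrow has the same kernel as $H^3(Y,\QQ)\to H^3(E,\QQ)$ \cite[8.2.7]{De}, so it has rank $b_3$ by Lemma \ref{lm:threefold}(3). The image $M$ of the first arrow is a Hodge substructure containing the product of $H^1(Y,\QQ)$ with an ample class. By the Hodge--Riemann relations the intersection form is nondegenerate on $M$, that is, $H^3(Y,\QQ)=M\oplus M^\perp$. By the projection formula $M^\perp$ restricts to zero on each $E_i$. This proves the claim.

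Thus $T_3$ surjects onto $(\QQ/\ZZ)^{b_3}$. The divisible subgroup $T_1\oplus T_3\subset T$ has corank at least $b_1+b_3$ at every prime, so it equals $T$. The kernel of the determinant on $T$ is then $T_3$.
\end{proof}

\begin{proposition}\label{prop:jets}
Let $m\geq 1$, and let $\Phi\subset E$ be closed of dimension at most $1$. There are smooth curves $Z_1,Z_2\subset Y$, possibly empty or disconnected, such that $Z_1-Z_2$ is numerically equivalent to $z_Y$, and
\[Z_1\cap mE=Z_2\cap mE\]
is a finite scheme disjoint from $\Phi$.
\end{proposition}
\begin{proof}
Write $z_Y=\sum n_i[C_i]$ and set $\zeta=\sum n_i[\cO_{C_i}]\in F^2$, so that $c_2(\zeta)=-z_Y$. The map $\CH_1(Y)\to F^2/F^3$ is well defined, and $F^3$ is generated by points of $Y^\circ$. Since $Nz_Y$ is interior, $N\zeta$ is a combination of sheaves supported in $Y^\circ$, and it restricts to zero on $mE$. By \ref{ss:K} and Lemma \ref{lm:torsion}, we can change $\zeta$ by a torsion class in $F^2$ so that $\zeta|_{mE}=0$. The numerical class of $c_2(\zeta)$ is unchanged.

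To pass to vector bundles we use a double, as Binda and Krishna do for zero-cycles with modulus \cite{BK}. Let $Y^+$ be the projective scheme obtained by gluing two copies of $Y$ along $mE$. Restriction to the first copy maps the $K$-theory of $Y^+$ relative to the second copy to $K(Y,mE)$. The homotopy fibre of this map satisfies Zariski descent \cite[\S 10]{TT}. Its homotopy sheaves are supported on $E$, and by (K3) they vanish in degrees at most $1$. As $\dim E\leq 2$, its $\pi_{-1}$ is zero, so the map is surjective on $K_0$.

Hence some class on $Y^+$ restricts to $\zeta$ on the first copy and to $0$ on the second. Write it as a difference $[A]-[B]$ of vector bundles, with restrictions $A',B'$ and $A'',B''$ to the two copies. Setting $V_1=A''\oplus B'$ and $V_2=A'\oplus B''$, we have
\[\zeta=[V_2]-[V_1],\qquad V_1|_{mE}\simeq V_2|_{mE}.\]
The two bundles have the same determinant and the same rank $\rho$, which we may assume to be at least $2$. So $c_2(V_1)-c_2(V_2)=-c_2(\zeta)$, and this difference does not change if we twist both by a line bundle. After a twist, each $V_i$ is globally generated and $H^0(Y,V_i)\to H^0(mE,V_i)$ is surjective.

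The space of pairs of sections of $V_1$ and $V_2$ which agree on $mE$ then surjects onto each $H^0(Y,V_i)$. Take $\rho-1$ general such pairs, and let $Z_i$ be the scheme where the sections of $V_i$ are dependent. By Kleiman's transversality theorem, $Z_i$ is a smooth curve of class $c_2(V_i)$ which misses $\Phi$ and meets $E$ in a finite set. The minors defining $Z_1$ and $Z_2$ generate the same ideal on $mE$.
\end{proof}

\subsection{}\label{ss:link}
The last step uses hypothesis (i). Embed $Y$ in $X'=X\times\PP^t$, by means of $Y\to X$ and a projective embedding of $Y$. Set $B=(X\smallsetminus U)\times\PP^t$ and $d=\dim X'$. Then $B$ has codimension at least $2$, its complement is smooth, and $Y\cap B=E$ as sets because $Y^\circ\to U$ is proper. A \emph{form} will mean a section of a positive power of a fixed very ample line bundle on $X'$.

Choose finitely many general very ample prime divisors $H$ on $P$ which span $\operatorname{NS}(P)_\QQ$. Each $h^*H$ is a divisor on $Y$ with no component in $E$. Let $H'$ be the closure of $(H\cap U)\times\PP^t$ in $X'$. It need not be Cartier along $B$.

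\begin{lemma}\label{lm:link}
There exist $m$ and $\Phi$ with the following property. For any $Z_1,Z_2$ as in Proposition \ref{prop:jets}, there is a one-cycle $W$ on $X'$, supported in $X'\smallsetminus B$, such that $H'\cdot W=h^*H\cdot(Z_1-Z_2)$ for each of the chosen divisors $H$.
\end{lemma}
\begin{proof}
Let $B^+$ be the union of $B$ and the divisors $H'$. Choose general forms $f=(f_1,\dots,f_{d-3})$ of large degree vanishing on $Y$. Their zero scheme $V(f)$ has pure dimension $3$, coincides with $Y$ at the generic point of $Y$, and has no component in $B^+$. Choose a form $y$ which vanishes on $B^+$ and on no component of $V(f)$. Choose also a form $a$, nonzero on $Y$, which annihilates the ideal of $Y$ in $V(f)$.

Let $\Phi$ be the set of points of $E$ which lie on a component of $V(f,y)$ or of $V(a)\cap Y$ not contained in $E$. It has dimension at most $1$, and it contains $E\cap h^*H$. Let $m\geq 2$ be at least the order of $ay|_Y$ along each component of $E$.

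Now take $Z_1$ and $Z_2$, and set $\Lambda=Z_1\cap E=Z_2\cap E$. Components missing $\Lambda$ can be absorbed into $W$, so we assume that there are none and that $\Lambda\neq\emptyset$.

\emph{Local equations.} Let $\Omega\subset X'$ be a small affine neighbourhood of $\Lambda$, on which we regard forms as functions. Since $\Lambda\cap\Phi=\emptyset$, on $\Omega$ we have $V(f,y)=E$ and $V(a)\cap Y\subset E$ as sets, and $I_E^m\subset ay\,\cO_Y$. Let $s=(s_1,s_2)$ be functions cutting out $Z_1$ in $Y$. As $Z_1\cap mE=Z_2\cap mE$, there are functions
\[s_j'=s_j+ay\,u_j\qquad(j=1,2)\]
which vanish on $Z_2$ and are congruent to $s_j$ modulo $I_E^m$ on $Y$. Their differentials on $Y$ are independent at $\Lambda$, because $m\geq 2$. So, shrinking $\Omega$, they cut out $Z_2$ in $Y$.

Consider the subschemes $C=V(f,s)$ and $C'=V(f,s')$ of $\Omega$, each defined by $d-1$ equations. Both meet $V(y)$ exactly in $\Lambda$. After shrinking $\Omega$ they are therefore curves, all of whose components meet $\Lambda$. The scheme $V(f)\smallsetminus V(y)$ is the disjoint union of $Y\smallsetminus V(y)$, where $a$ is invertible, and of a scheme on which $a=0$. On the latter $s=s'$. Hence, inside $\Omega$,
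\begin{equation}\label{eq:residual}
C\smallsetminus\Lambda=(Z_1\smallsetminus\Lambda)\sqcup R,\qquad C'\smallsetminus\Lambda=(Z_2\smallsetminus\Lambda)\sqcup R
\end{equation}
for one and the same scheme $R$, disjoint from $Y$.

\emph{Two links.} Let $G_1\subset X'$ be cut out by $d-1$ general forms of large degree in the ideal of the schematic closure of $C$. It is a curve with no component in $B^+$. It coincides with $C$ near $\Lambda$, so we may assume $G_1\cap\Omega=C$.

By \eqref{eq:residual}, the schemes $C'$ and $G_1\smallsetminus(Z_1\cup Z_2)$ glue to a closed subscheme of the open set $\Omega\cup(X'\smallsetminus(Z_1\cup Z_2))$. This open set contains $B$ and has finite complement. Let $G'$ be the schematic closure of the glued scheme. Then $[G']=[G_1]-Z_1+Z_2$, and the ideal of $G'$ is locally generated by $d-1$ elements on the open set.

Let $G_2$ be cut out by $d-1$ general forms of large degree in the ideal of $G'$. It coincides with $G'$ near the finite set $G'\cap B$ and at the generic points of $G'$. Since $\dim B\leq d-2$, it has no other points in $B$. Thus
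\[[G_2]=[G_1]-Z_1+Z_2+R',\]
where $R'$ is supported in $X'\smallsetminus B$ and has no component in $B^+$.

\emph{Degrees.} Let $G_i^0$ be a general complete intersection of forms of the same degrees as those defining $G_i$. It is supported in $X'\smallsetminus B$. Intersecting the variety $H'$ with the $d-1$ Cartier divisors defining $G_i$, we get \cite[\S 7.1]{Fu}
\[H'\cdot G_i^0=\sum_{x\in H'\cap G_i}e\bigl(I_{G_i}\cO_{H',x}\bigr),\]
where $e$ is the Samuel multiplicity. For $x\notin B$, the summand is the local intersection number of the Cartier divisor $H'$ with the cycle $[G_i]$.

For $x\in B$ the ideals $I_{G_1}\cO_{H',x}$ and $I_{G_2}\cO_{H',x}$ are equal. If $x\notin\Lambda$ this is because $G_1=G_2$ near $x$. If $x\in\Lambda$, they are generated by $(f,s)$ and $(f,s')$, and $y$ vanishes on $H'$. Subtracting the two formulas, and recalling that $h^*H$ misses $\Lambda$, we obtain
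\[H'\cdot(G_1^0-G_2^0)=h^*H\cdot(Z_1-Z_2)-H'\cdot R'.\]
So $W=G_1^0-G_2^0+R'$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moving}]
Take $Y$ and $z_Y$ as in Lemma \ref{lm:threefold}. If $E$ is empty, then $z=h_*z_Y$ is interior. Otherwise choose $m$ and $\Phi$ by Lemma \ref{lm:link}, and then $Z_1$ and $Z_2$ by Proposition \ref{prop:jets}. Project the resulting cycle $W$ from $U\times\PP^t$ to $U$. We get an interior cycle on $P$ whose degree on each $H$ is $h^*H\cdot z_Y=H\cdot z$. The divisors $H$ span $\operatorname{NS}(P)_\QQ$, so this cycle is numerically equivalent to $z$.
\end{proof}

\section{The invariants of Kodaira fibrations}\label{sec:kodaira}
\subsection{}
We now combine the two previous sections. If $S\to C$ is a smooth family of curves of genus $g$ over a smooth projective curve, with a section $\Sigma$, then
\[\sigma(S)=4\deg_C\lambda,\qquad\Sigma^2=-\deg_C\psi;\]
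for the first formula see \cite{At} and \cite[\S 1]{LLR}. When $C$ is connected and $\deg_C\lambda>0$, the family is a Kodaira fibration.

\begin{theorem}\label{thm:cone}
There is a nonempty open cone in $\mathbb{R}^2$ in which all but finitely many lattice points are of the form $(\sigma(S)/4,-\Sigma^2)$, for a Kodaira fibration $S$ of fibre genus $g$ with a section $\Sigma$.
\end{theorem}

From now on $U$ and $X$ are the varieties of Lemma \ref{lm:U}.

\begin{lemma}\label{lm:dual}
There are integral combinations $W_1$ and $W_2$ of complete curves in $U$ on which $(\lambda,\psi)$ has degrees $(1,0)$ and $(0,1)$.
\end{lemma}
\begin{proof}
Fix $i\in\{1,2\}$. By definition $z_i$ is an integral combination of maps $\PP^1\to\Mbar_{g,1}$. The pullback of $\cI$ along such a map is a smooth projective variety, on which $\eta^{r-1}$ is the class of a one-cycle. Hence $\eta^{r-1}p^*z_i$ is the class of an integral combination $\sum n_j\nu_j$ of maps $\nu_j\colon C_j\to\cI$ from smooth projective curves. By Lemma \ref{lm:U} it is also the class of a $\QQ$-cycle $w$ supported in $U$. As $p_*w=z_i$, the degrees of $\lambda$ and $\psi$ on $w$ are those of Proposition \ref{prop:cycles}.

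Let $P$ be a smooth projective compactification of $U$, and let $\Delta\subset\cI\times P$ be the closure of the diagonal of $U$. Since $\cI\times P$ is a smooth quotient stack, we can form the integral class
\[z=\sum_jn_j\,\mathrm{pr}_{P*}(\nu_j\times\mathrm{id})^*[\Delta]\in\CH_1(P).\]
By the projection formula, its image in $\CH_1(P)_\QQ$ is obtained by applying the correspondence $\Delta$ to $w$. Over $U$ this correspondence is the identity, so the image is $w$. Thus a positive multiple of $z$ is interior.

By Lemma \ref{lm:U} and Theorem \ref{thm:moving}, there is an interior cycle $W_i$ on $P$ numerically equivalent to $z$, and so to $w$. The line bundles $\lambda$ and $\psi$ extend from $U$ to $P$, so they have the same degrees on $W_i$ as on $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Embed the normalizations of the components of $W_1$ and $W_2$ disjointly in $\PP^3$. Together with their maps to $U$, this gives a smooth complete curve in $U\times\PP^3$. Let $T\subset X\times\PP^3$ be a general complete intersection surface of large degree containing that curve, with its reduced structure. It is irreducible, its intersection $T^\circ$ with $U\times\PP^3$ is smooth \cite{AK}, and $T\smallsetminus T^\circ$ is finite. The cycles $W_i$ lift to Cartier divisors $D_i$ on $T$, supported in $T^\circ$.

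Choose a general very ample divisor $H\subset T^\circ$ on $T$ such that the four divisors $H\pm D_i$ are base point free. Let $v=(v_1,v_2)$ be the degree of $(\lambda,\psi)$ on $H$. The map $T^\circ\to M_g$ is not constant, since $\lambda$ has degree $1$ on $D_1$. So it is not constant on $H$, and $v_1\geq 1$.

For integers $a,b,k$ with $|a|+|b|<k$, the divisor $aD_1+bD_2+kH$ is very ample. A general member of its linear system is a smooth connected curve in $T^\circ$, and therefore carries a smooth family of pointed curves of genus $g$. Computing on a resolution of $T$, we see that $(\lambda,\psi)$ has degree
\begin{equation}\label{eq:degrees}
(a,b)+kv
\end{equation}
on this curve.

Consider the cone of the points $tu$ with $t>0$ and $\|u-v\|_1<1/2$. Its points have positive first coordinate. For such a point and $k=\lfloor t\rfloor$ we have $\|tu-kv\|_1\leq t/2+\|v\|_1$, which is less than $k$ when $t$ is large. Hence all but finitely many lattice points of the cone are of the form \eqref{eq:degrees}.
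\end{proof}

\begin{corollary}\label{cor:signature}
All but finitely many positive multiples of $4$ are signatures of Kodaira fibrations of fibre genus $g$.
\end{corollary}
\begin{proof}
In \eqref{eq:degrees} take $b=0$ and $0\leq a<v_1<k$. Every sufficiently large integer is of the form $a+kv_1$.
\end{proof}

\begin{corollary}\label{cor:homology}
The classes of Kodaira fibrations with a section generate the groups $H_2(\Mod_{g,1},\ZZ)$ and $H_2(\Mod_g,\ZZ)$ if $g\geq 4$. They generate them modulo torsion if $g=3$.
\end{corollary}
\begin{proof}
By \ref{ss:facts}, the kernels of
\[(\lambda,\psi)\colon H_2(\Mod_{g,1},\ZZ)\longrightarrow\ZZ^2,\qquad\lambda\colon H_2(\Mod_g,\ZZ)\longrightarrow\ZZ\]
are the torsion subgroups, and these vanish for $g\geq 4$ \cite{KS}. The lattice points of a nonempty open cone generate $\ZZ^2$, even after removing finitely many of them. So the result follows from Theorem \ref{thm:cone}.
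\end{proof}

\end{document}
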